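\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsfonts,amsmath}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\pf}{\noindent{\em Proof. \ }}
\newcommand{\eop}{\hfill$\boxtimes$\par\vspace*{2ex}}
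\newcommand{\rem}[1]{\vspace*{1ex}\noindent{\em Remark #1.}}

\begin{document}

\title{Products of linear forms and shrinking targets\\ at the critical rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a semisimple Lie group, $\Gamma$ an irreducible lattice and $\{a_t\}$ a
diagonalisable subgroup of rank $r\ge2$. We consider the points of $G/\Gamma$ whose full
orbit eventually avoids targets of measure about $c\|t\|^{1-r}$. For small $c$ we obtain an
exact formula for their Hausdorff dimension. In particular, for $d\ge3$ the unimodular lattices
in $\RR^d$ satisfying $\liminf|v_1\cdots v_d|(\log|v|)^{d-2}\ge c$ form a set of dimension
$d^2-1-\gamma_dc$, with $\gamma_d$ explicit. This determines the power of the logarithm at
which the exceptional set in the conjecture of Cassels--Swinnerton-Dyer and Margulis attains
full dimension. We also find the corresponding threshold in the logarithm law for flats, and
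treat orbits that avoid shrinking balls, including those in compact quotients.
\end{abstract}

{\small
\noindent\emph{Key words and phrases}: products of linear forms, diagonal actions, shrinking
targets, Hausdorff dimension

\medskip
\noindent\emph{AMS Subject classification}: 37A17, 11H46, 11J83, 37C45
}

\section{Introduction}

A lattice $\Lambda\subset\RR^d$ is called \emph{admissible} if the product
$$N(v):=|v_1\cdots v_d|$$
is bounded away from zero on $\Lambda\setminus\{0\}$. For unimodular $\Lambda$, this says that
the orbit of $\Lambda$ under the diagonal group is bounded in
$X_d:=\SL_d(\RR)/\SL_d(\ZZ)$. When $d=2$, admissible lattices come from pairs of badly
approximable numbers and form a set of full Hausdorff dimension. When $d\ge3$, a conjecture of
Cassels and Swinnerton-Dyer \cite{CSD}, put in dynamical form by Margulis \cite{Ma}, predicts
that all of them come from totally real number fields. To measure how close a lattice is to
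being admissible, let
$$
\ell_\lambda(\Lambda):=\liminf_{v\in\Lambda,\ |v|\to\infty}N(v)\,(\log|v|)^{\lambda}
\qquad(\lambda\ge0).
$$
Throughout, $|\cdot|$ is the supremum norm and $\dim$ is Hausdorff dimension. The typical
behaviour was found by Skriganov \cite{Sk} and by Kleinbock and Margulis \cite{KM99}.

\begin{known}
For almost every $\Lambda\in X_d$ we have $\ell_\lambda(\Lambda)=\infty$ if $\lambda>d-1$, and
$\ell_\lambda(\Lambda)=0$ if $\lambda\le d-1$.
\end{known}

\noindent At the other extreme there is the theorem of Einsiedler, Katok and Lindenstrauss
\cite{EKL}.

\begin{known}
For $d\ge3$, the admissible lattices form a subset of $X_d$ of dimension $d-1$.
\end{known}

Since $\dim X_d=d^2-1$, the following problem arises.
\begin{quote}
\emph{For which $\lambda$ does $\{\ell_\lambda>0\}$ have full dimension, and what happens at
the critical value of $\lambda$?}
\end{quote}
The parallel problem for Littlewood's conjecture was raised by Badziahin and Velani \cite{BV}.
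They conjectured that the pairs $(x,y)$ with $\liminf q\,h(q)\|qx\|\,\|qy\|>0$ have full
dimension already for $h(q)=\log q$, which is one logarithm below the threshold for measure.
Bugeaud and Moshchevitin \cite{BM} obtained $h(q)=\log^2q$ by the method of Peres and Schlag
\cite{PS}. Badziahin \cite{Ba} reached $\log q\,\log\log q$, and Fregoli and Kleinbock
\cite{FK} extended his theorem to higher dimensions with the same extra factor $\log\log q$.
Those results concern a cone in the diagonal group, whereas the problem above concerns the
whole group. We solve it with no extra factor, find the exact dimension at the critical
exponent for small constants, and do the same on general homogeneous spaces.

\subsection{Higher rank actions and our results}\label{S:results}

For $d\ge3$ let
$$
\gamma_d:=\frac{2^{d-1}}{\zeta(d)}\int\big(\max_i t_i\big)^{2-d}\,dt_1\cdots dt_{d-1},
$$
where the integral is over all $t\in\RR^d$ with $t_1+\dots+t_d=0$ and
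$\max_{i,j}(t_i-t_j)\le1$. For example, $\gamma_3=24\log2/\zeta(3)$.

\begin{theorem}\label{T:forms}
Let $d\ge3$. There exists $c_d>0$ such that
$$
\dim\{\Lambda\in X_d:\ell_{d-2}(\Lambda)\ge c\}\ =\ d^2-1-\gamma_d\,c\qquad(0<c<c_d).
$$
Consequently, $\{\ell_\lambda>0\}$ has full dimension if and only if $\lambda\ge d-2$.
\end{theorem}

For the rest of the paper, $G$ is a connected semisimple Lie group with trivial centre and no
compact factors, and $\Gamma$ is an irreducible lattice in $G$. We put $X:=G/\Gamma$ and
$D:=\dim X$. The space $X$ carries the invariant probability measure $m$ and the metric $\dist$
induced by a right-invariant Riemannian metric on $G$. Let $\fa$ be a subspace of dimension
$$r\ge2$$
of a maximal $\RR$-split abelian subalgebra of the Lie algebra of $G$. For $t\in\fa$ write
$$a_t:=\exp t\qquad\text{and}\qquad\|t\|:=\max_\alpha\alpha(t),$$
where $\alpha$ runs over the restricted roots. This is a norm, and
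$\|\Ad a_t\|\asymp e^{\|t\|}$.

Suppose first that $X$ is not compact. Let $\Delta:X\to\RR$ be a Lipschitz function whose tail
$\Psi(s):=m\{\Delta>s\}$ satisfies
\begin{equation}\label{E:DL}
0<\Psi(s)\ll\Psi(s+1)\qquad\text{and}\qquad\log\Psi(s)\sim-ks\quad(s\to\infty)
\end{equation}
for some $k>0$. The basic example is the distance to a fixed point of the associated locally
symmetric space \cite{KM99}. For it, the logarithm law of \cite{KM99} states that
$$L(x):=\limsup_{t\in\fa,\ \|t\|\to\infty}\frac{\Delta(a_tx)}{\log\|t\|}$$
equals $r/k$ for almost every $x$.

\begin{theorem}\label{T:flats}
Let $\Delta$ satisfy \eqref{E:DL}. Then $\{x\in X:L(x)\le b\}$ has dimension $D$ if and only if
$b\ge(r-1)/k$.
\end{theorem}

The next statement applies whether or not $X$ is compact.

\begin{theorem}\label{T:balls}
Let $\cZ$ be a lattice in $\fa$, and normalise the volume on $\fa$ so that $\cZ$ has covolume
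one. Let $p\in X$ satisfy $a_tp\ne p$ for all $t\in\cZ\setminus\{0\}$. For large $t$, let $B_t$
be the ball with centre $p$ and measure $c\|t\|^{1-r}$. If $c>0$ is sufficiently small, then
$$
\dim\{x\in X:a_tx\notin B_t\text{ for all large }t\in\cZ\}
\ =\ D-c\,r\vol\{t\in\fa:\|t\|\le1\}.
$$
\end{theorem}

\rem{1} For $r=1$ the critical targets have constant size. In this sense the above results
are higher rank counterparts of the theorem of Kleinbock and Margulis \cite{KM96} that bounded
orbits of a diagonalisable flow have full dimension.

\rem{2} We do not determine how large $c$ may be in the two dimension formulae. For
$0<\lambda<d-2$, Theorem~\ref{T:forms} bounds $\dim\{\ell_\lambda>0\}$ away from $d^2-1$ but
does not give its value.

\section{The main strategy}

All three theorems are deduced from a statement about arbitrary targets.

\subsection{A general theorem}

Fix a lattice $\cZ\subset\fa$ and use a basis of it to identify $\fa$ with $\RR^r$ and $\cZ$
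with $\ZZ^r$. For $t\in\cZ$ with $\|t\|\ge2$ put
$$
Q_t:=t+[0,1)^r,\qquad\rho_t:=\lceil\log^2\|t\|\rceil,\qquad\bQ_t:=t+[0,\rho_t)^r.
$$
Let $(U_\tau)_{\tau\in\fa}$ be any family of subsets of $X$, and let
$$E:=\{x\in X:a_\tau x\notin U_\tau\text{ for all large }\tau\in\fa\}.$$
Actions of $\cZ$ are included by taking $U_\tau=\emptyset$ for $\tau\notin\cZ$. Fix $A\ge1$ and
define
$$
U^+_\tau:=\{x:\dist(x,U_\tau)<\|\tau\|^{-A}\},\qquad
U^-_\tau:=\{x:\dist(x,X\setminus U_\tau)>\|\tau\|^{-A}\}.
$$
For $P\subset\fa$ let $T(P):=\bigcup_{\tau\in P}a_{-\tau}U_\tau$, and define $T^\pm(P)$ in the
same way from $U^\pm_\tau$. Finally, let
\begin{equation}\label{E:gamma}
\gamma^\pm:=\limsup_{n\to\infty}\ \frac1n\sum_{t\in\cZ,\ 2\le\|t\|\le n}
\rho_t^{-r}\,m\big(T^\pm(\bQ_t)\big).
\end{equation}
The large cubes $\bQ_t$ ensure that a cluster of nearby visits to the target is counted once.

\begin{theorem}\label{T:main}
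There exists $c_0=c_0(X,\cZ,A)\in(0,1)$ with the following property. If
\begin{equation}\label{E:small}
m\big(T^+(Q_t)\big)\le c_0\|t\|^{1-r}\qquad\text{for all large }t\in\cZ,
\end{equation}
then for every non-empty open set $V\subset X$ we have
$$D-\gamma^+\ \le\ \dim(E\cap V)\ \le\ D-\gamma^-.$$
\end{theorem}

\subsection{The sieve for Theorem \ref{T:main}}\label{S:sieve}

Let $n_0$ be a large integer and let $\vartheta(y):=\min\{1,\max\{0,y\}\}$. For $t\in\cZ$ with
$\|t\|>n_0$ define
\begin{align*}
\varphi^+_t(x)&:=\sup_{\tau\in Q_t}\vartheta\big(2-2\|\tau\|^A\dist(a_\tau x,U_\tau)\big),\\
\varphi^-_t(x)&:=\sup_{\tau\in Q_t}\vartheta\big(2\|\tau\|^A\dist(a_\tau x,X\setminus U_\tau)-1\big),
\end{align*}
and put $\varphi^\pm_t:=0$ if $\|t\|\le n_0$. We write $(\varphi_t)$ for either of these two
families. For $\|t\|>n_0$, $g\in G$ and $x\in X$ we have
\begin{gather}
\mathbf 1_{T^-(Q_t)}\le\varphi_t\le\mathbf 1_{T^+(Q_t)},\label{E:sandwich}\\
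|\varphi_t(gx)-\varphi_t(x)|\ll\|t\|^A\dist(a_tga_{-t},1).\label{E:lip}
\end{gather}
Integrals without a specified measure are taken over $X$ with respect to $m$.

Fix a total order $\prec$ on $\cZ$ along which $\|t\|$ is non-decreasing. Let $A_1$ be the
constant given in \eqref{E:A1} below. For $\|t\|>n_0$ put
$$
\cN_t:=\{t'\prec t:\|t-t'\|\le A_1\log\|t\|\},\qquad
\psi_t:=\varphi_t\prod_{t'\in\cN_t}(1-\varphi_{t'}),\qquad q_t:=\int\psi_t,
$$
and put $q_t:=0$ otherwise. Roughly, $q_t$ is the probability that a cluster of visits begins
at time $t$.

\begin{lemma}\label{L:q}
As $n\to\infty$ we have $\sum_{\|t\|\le n}q_t\le(\gamma^++o(1))n$, uniformly in $n_0$. For
fixed $n_0$ we also have $\limsup_n n^{-1}\sum_{\|t\|\le n}q_t\ge\gamma^-$.
\end{lemma}

The lemma is proved in \S\ref{S:prelim}. Now fix $\sigma>\gamma^+$ and a non-zero, compactly
supported Lipschitz function $f_0:X\to[0,1]$. Let $\chi_l:X\to[0,1]$, for integers $l>n_0$, be
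any functions such that
\begin{equation}\label{E:chi}
\chi_l\text{ is $e^l$-Lipschitz}\qquad\text{and}\qquad\int\chi_l\le e^{-\sigma l}.
\end{equation}
They will serve to remove a hypothetical efficient cover of $E\cap V$. For $y\in\RR$ let
\begin{equation}\label{E:F}
F_y:=f_0\prod_{n_0<l\le y}(1-\chi_l)\prod_{n_0<\|t\|\le y}(1-\varphi_t),
\qquad S(y):=\int F_y .
\end{equation}

\begin{proposition}\label{P:main}
Suppose that \eqref{E:small} holds with $c_0$ sufficiently small, and that $n_0$ is sufficiently
large. Then, for all $\chi_l$ satisfying \eqref{E:chi} and all $n>n_0$, we have $S(n)>0$ and
$$\log S(n)=-\sum_{\|t\|\le n}q_t+O(\sqrt n\,).$$
\end{proposition}

The proposition is proved by inserting the factors in \eqref{E:F} one at a time. As in
\cite{PS,BV} and \cite[\S4]{ABV}, the induction hypothesis says that the surviving mass decays
slowly, so that one may look back $J$ steps at the price of a factor $e^{\delta J}$. At time
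$n$ we need $J\asymp\log n$, and the price is a small power of $n$. This is acceptable in error
terms but not in the main term. We therefore retain almost all of the recent constraints, and
show that they are independent of the new one by using two root subgroups. What makes this
possible is that the relevant mixing estimates require regularity only along a single copy of
$\SL_2(\RR)$.

\subsubsection{Proof of Theorem \ref{T:main} modulo Lemma \ref{L:q} and Proposition \ref{P:main}}

\emph{The upper bound.} The set $E$ is a countable union of relatively compact sets $\cK$ for
each of which there is an $n_1$ such that $a_\tau\cK\cap U_\tau=\emptyset$ whenever
$\|\tau\|\ge n_1$. Fix such a $\cK$. Take $\varphi_t=\varphi_t^-$, $\chi_l=0$, $f_0=1$ near
$\cK$, and $n_0$ large. Then, for large $n$, we have $F_n=1$ on the
$n^{-A-1}e^{-n}$-neighbourhood of $\cK$. By Proposition~\ref{P:main} and Lemma~\ref{L:q}, this
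neighbourhood has measure at most $e^{-\gamma^-n+o(n)}$ along a sequence $n\to\infty$. Hence the
lower box dimension of $\cK$, and so $\dim\cK$, is at most $D-\gamma^-$.

\emph{The lower bound.} Suppose that $\dim(E\cap V)<D-\sigma$ for some $\sigma>\gamma^+$. Take
$\varphi_t=\varphi^+_t$, take $f_0$ supported in $V$, and fix $n_0$ as in
Proposition~\ref{P:main}. Since $\varphi_t^+=1$ on a neighbourhood of $T(Q_t)$, the compact set
$$\cK:=\operatorname{supp}f_0\ \cap\bigcap_{\|t\|>n_0}\overline{\{\varphi_t<1\}}$$
lies in $E\cap V$. So it is covered by finitely many open balls $B(x_i,\varrho_i)$ with
$\varrho_i<e^{-n_0}$ and with $\sum\varrho_i^{D-\sigma}$ as small as we please. Let
$$\chi_l(x):=\max\big\{\vartheta\big(2-\dist(x,x_i)/\varrho_i\big):e^{-l}\le\varrho_i<e^{1-l}\big\},$$
where an empty maximum is zero. Then $\int\chi_l\ll e^{-\sigma l}\sum\varrho_i^{D-\sigma}$, so
we may assume that \eqref{E:chi} holds. By Proposition~\ref{P:main}, the nested compact sets
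$\operatorname{supp}F_n$ are non-empty. A point of their intersection lies in $\cK$ but in none
of the balls. This contradiction proves the theorem.\eop

\section{Preliminaries for Proposition \ref{P:main}}\label{S:prelim}

Write $\Cov(\phi_1,\phi_2):=\int\phi_1\phi_2-\int\phi_1\int\phi_2$. We use the following known
facts.

\begin{itemize}
\item[(F1)] \emph{Exponential mixing.} There exist $\kappa_0>0$ and an $L^2$-Sobolev norm
$\mathcal S$ such that
$$|\Cov(\phi_1\circ g,\phi_2)|\ll\|\Ad g\|^{-\kappa_0}\mathcal S(\phi_1)\mathcal S(\phi_2)$$
for all $g\in G$ and all smooth vectors $\phi_1,\phi_2\in L^2(X)$. See \cite[\S3]{KM99} and, for
the underlying spectral gap when $\Gamma$ is cocompact, \cite{KS}.
\item[(F2)] A unitary representation of $\SL_2(\RR)$ whose matrix coefficients are square
integrable on a dense subspace is weakly contained in the regular representation \cite{CHH}.
\item[(F3)] The average of $M$ free generators of a free group has norm at most $2M^{-1/2}$ in
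the regular representation \cite{AO}.
\end{itemize}

For each restricted root $\alpha$ fix a corresponding homomorphism $\SL_2(\RR)\to G$, through
which $\SL_2(\RR)$ acts on $X$. Denote the images of
$$
\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad
\begin{pmatrix}e^{y/2}&0\\0&e^{-y/2}\end{pmatrix}
$$
by $u^+_\alpha(s)$, $u^-_\alpha(s)$ and $h_y$. Then $h_y$ commutes with $a_t$, and
\begin{equation}\label{E:conj}
a_tu^\pm_\alpha(s)a_{-t}=u_\alpha^\pm(e^{\pm\alpha(t)}s).
\end{equation}
After conjugating by some $h_y$, we may assume that $\dist(u^+_\alpha(s),1)\le|s|$. We say that
$\phi$ is \emph{$L$-Lipschitz along $u^\pm_\alpha$} if
$|\phi(u_\alpha^\pm(s)x)-\phi(x)|\le L|s|$ for all $s$ and $x$.

\begin{lemma}\label{L:indep}
There exists $\kappa\in(0,1)$ with the following property. Let $\alpha$ be a root, $y\in\RR$,
$\varepsilon>0$, and let $\phi_1,\phi_2:X\to[-1,1]$ be measurable. If $\phi_1$ is
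$\varepsilon e^{y}$-Lipschitz along $u_\alpha^+$ and $\phi_2$ is $\varepsilon e^{-y}$-Lipschitz
along $u_\alpha^-$, then
$$|\Cov(\phi_1,\phi_2)|\ll\varepsilon^\kappa .$$
\end{lemma}

\pf We may assume that $\varepsilon<1$ and, on composing both functions with $h_{-y}$, that
$y=0$. Let $M:=\lceil\varepsilon^{-1/2}\rceil$ and $g_l:=u_\alpha^+(2l)u_\alpha^-(-2l)$ for
$1\le l\le M$. Then
$$
\Cov(\phi_1,\phi_2)=\Cov\big(\phi_1\circ u^+_\alpha(2l),\,\phi_2\circ u^-_\alpha(2l)\big)+O(M\varepsilon)
=\Cov(\phi_1\circ g_l,\phi_2)+O(M\varepsilon).
$$
The two unipotent matrices with off-diagonal entry $2$ freely generate a discrete subgroup of
$\SL_2(\RR)$. Hence so do the matrices defining $g_1,\dots,g_M$.

We now use the spectral transfer argument of Nevo \cite{Ne}. Let $\pi$ be the representation of
$\SL_2(\RR)$ on the functions of mean zero in $L^2(X)$. By (F1) and (F2), there is an even
integer $p$ such that $\pi^{\otimes p}$ is weakly contained in the regular representation. The
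$p$th power of a matrix coefficient of $\pi$ is a matrix coefficient of $\pi^{\otimes p}$. So
Jensen's inequality and (F3) give
$$
\Big(\frac1M\sum_{l}\Cov(\phi_1\circ g_l,\phi_2)\Big)^p
\le\frac1M\sum_l\Cov(\phi_1\circ g_l,\phi_2)^p\le2M^{-1/2}.
$$
The lemma follows, since there are finitely many roots.\eop

We fix the constants
\begin{equation}\label{E:A1}
A_1:=2A+4r/\kappa\qquad\text{and}\qquad K:=2+12/\kappa .
\end{equation}
Suppose that $\|t\|=n$, $\|t'\|\asymp n$ and $\|t-t'\|>A_1\log n$. Choose a root $\alpha$ with
$\alpha(t'-t)=\|t'-t\|$. By \eqref{E:lip} and \eqref{E:conj}, Lemma~\ref{L:indep} applies to
$\varphi_t$ and $\varphi_{t'}$ with $\varepsilon\ll n^{A-A_1/2}$. Together with
\eqref{E:small} and \eqref{E:sandwich}, this gives
\begin{equation}\label{E:pair}
\int\varphi_t\varphi_{t'}\ll n^{2-2r}.
\end{equation}

\noindent{\em Proof of Lemma \ref{L:q}. \ } Let $\|t\|=n$ be large. We have the identity
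$$
1-\prod_{t'\in\bQ_t\cap\cZ}(1-\varphi_{t'})
=\sum_{t'\in\bQ_t\cap\cZ}\varphi_{t'}\prod_{t''\in\bQ_t\cap\cZ,\ t''\prec t'}(1-\varphi_{t''}).
$$
If $\cN_{t'}\subset\bQ_t$, then by \eqref{E:pair} the term indexed by $t'$ has integral
$q_{t'}+O(\rho_t^rn^{2-2r})$. There are $O(\rho_t^{r-1}\log n)$ other indices $t'$, and for each
of them both the integral and $q_{t'}$ are $O(n^{1-r})$. Hence, by \eqref{E:sandwich},
$$
m\big(T^-(\bQ_t)\big)\ \le\sum_{t'\in\bQ_t\cap\cZ}q_{t'}+o(\rho_t^rn^{1-r})\ \le\ m\big(T^+(\bQ_t)\big).
$$
Here the error term is uniform in $n_0$, and the first inequality requires $n>2n_0$. Divide by
$\rho_t^r$ and sum over all $t$ in a large ball. As $\|t'\|\to\infty$ we have
$\sum_{t:\,t'\in\bQ_t}\rho_t^{-r}\to1$. Moreover, if the ball has radius $R$, the indices $t'$
within $O(\log^2R)$ of its boundary contribute $O(\log^2R)$. The lemma now follows from
\eqref{E:gamma}.\eop

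For the rest of this section fix a root $\alpha$ and write $u:=u^+_\alpha$. Give $\SL_2(\RR)$
the right-invariant metric for which the generators of the three one-parameter groups above are
orthonormal. A measurable function $\phi:X\to[-1,1]$ is said to be \emph{$(y,J)$-regular} if
$$
|\phi(h_{-y}gh_yx)-\phi(x)|\le e^J\dist(g,1)\qquad\forall\ g\in\SL_2(\RR),\ x\in X.
$$
No regularity is required in the other directions. Let
$$\cA_j\phi(x):=\int_0^1\phi\big(u(se^{-j})x\big)\,ds.$$
The following properties are obtained by conjugating $g$.
\begin{itemize}
\item[(R1)] A $(y,J)$-regular function is $(y',J+|y-y'|)$-regular.
\item[(R2)] If $\phi$ is $(y,J)$-regular and $j\ge y$, then $\cA_j\phi$ is $(y,J+O(1))$-regular.
\item[(R3)] The function $\varphi_t$ is $(\alpha(t),A\log\|t\|+O(1))$-regular.
\end{itemize}

\begin{lemma}\label{L:mix}
Let $\phi$ be $(y,J)$-regular with $J\ge0$, and let $j:=y-KJ/2$. Then
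$$
\int_0^1\!\!\int_0^1\big|\Cov\big(\phi\circ u(s_1e^{-j}),\phi\circ u(s_2e^{-j})\big)\big|\,ds_1ds_2
\ll e^{-6J}.
$$
In particular, $\|\cA_j\phi-\int\phi\|_2\ll e^{-3J}$.
\end{lemma}

\pf Put $\phi':=\phi\circ h_{-y}$ and $w:=(s_1-s_2)e^{y-j}$. The covariance in question equals
$\Cov(\phi'\circ u(w),\phi')$. Write $u(w)=k_1h_bk_2$, where $k_1,k_2$ are rotations and
$e^{b/2}\asymp1+|w|$. The function $\phi'\circ k_2^{-1}$ is $O(e^J)$-Lipschitz along
$u_\alpha^+$, and $\phi'\circ(k_1h_b)$ is $O(e^{J-b})$-Lipschitz along $u_\alpha^-$. By
Lemma~\ref{L:indep}, the covariance is $O((e^J/|w|)^\kappa)$. Since $\kappa<1$, the integral is
$O(e^{\kappa(1-K/2)J})=O(e^{-6J})$.\eop

The next lemma shows that a regular function with small integral remains small when integrated
against a sparse density. For a bounded continuous function $f\ge0$ let
$$f^{[j]}(x):=\sup\{f(x'):\dist(x,x')<e^{-j}\}.$$

\begin{lemma}\label{L:key}
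Let $0<\delta\le K^{-2}$ and suppose that $\int f^{[j]}\le Me^{\delta(y-j)}$ for all real
$j\le y$. Let $\phi:X\to[0,1]$ be $(y,J)$-regular, with $J$ sufficiently large in terms of $X$.
Then
$$\int f\phi\ \ll\ M\Big(e^{\delta KJ}\int\phi+e^{-J}\Big).$$
\end{lemma}

\pf Put $J_i:=K^iJ$, $j_0:=y$ and $\phi_0:=\phi$, and define inductively
$$j_{i+1}:=j_i-KJ_i/2,\qquad\phi_{i+1}:=\Big|\cA_{j_{i+1}}\phi_i-\int\phi_i\Big|.$$
By (R1) and (R2), $\phi_i$ is $(j_i,J_i)$-regular. So Lemma~\ref{L:mix} gives
$\int\phi_{i+1}\le e^{-2J_i}$. For $0\le s\le1$ we have
$f^{[j_i-1]}\circ u(se^{-j_{i+1}})\le f^{[j_{i+1}-1]}$. Since $m$ is invariant, it follows that
$$
\int f^{[j_i-1]}\phi_i\le\int f^{[j_{i+1}-1]}\cA_{j_{i+1}}\phi_i
\le\int\phi_i\cdot\int f^{[j_{i+1}-1]}+\int f^{[j_{i+1}-1]}\phi_{i+1}.
$$
The last term tends to zero as $i\to\infty$, and $y-j_{i+1}\le J_{i+1}$. On summing over $i$ we
obtain
$$
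\int f\phi\ll M\sum_{i\ge0}e^{\delta J_{i+1}}\int\phi_i
\le M\Big(e^{\delta KJ}\int\phi+\sum_{i\ge0}e^{(\delta K^2-2)J_i}\Big),
$$
and the lemma follows.\eop

\section{Proof of Proposition \ref{P:main}}

Let
$$A_2:=A_1+A+r+1\qquad\text{and}\qquad\delta:=(16K^2A_2)^{-1}.$$
There are $O(y^{r-1})$ points $t\in\cZ$ with $y<\|t\|\le y+1$. Hence we can choose $c_0$ so
small that \eqref{E:small} implies
\begin{equation}\label{E:load}
\sum_{y<\|t\|\le y+1}q_t\le\delta/4\qquad\forall\ y\in\RR .
\end{equation}
This is the only condition imposed on $c_0$. Implied constants in this section do not depend
on $n_0$ or on the $\chi_l$.

Assign \emph{level} $l$ to the factor $1-\chi_l$ and level $\|t\|$ to the factor $1-\varphi_t$.
List the factors in order of level, respecting $\prec$. Consider a factor of level $n>n_0$. Let
$f$ be the product of $f_0$ and all earlier factors, and let $Z:=\int f$. We prove by induction
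that, according to the type of the factor,
\begin{equation}\label{E:ind}
\int f\chi_n\le n^{-2}Z\qquad\text{or}\qquad\Big|\int f\varphi_t-q_tZ\Big|\le n^{1/2-r}Z .
\end{equation}
Since $q_t\le\|t\|^{1-r}$ and $\sum_{0<\|t\|\le n}\|t\|^{1/2-r}\ll\sqrt n$, the proposition
follows from \eqref{E:ind} on taking logarithms.

Assume that \eqref{E:ind} holds for all earlier factors, and fix $\sigma'\in(\gamma^+,\sigma)$.
If $n_0$ is large, then \eqref{E:load} and Lemma~\ref{L:q} give
\begin{equation}\label{E:slow}
S(y)\le2e^{\delta(n-y)}Z\quad(y\le n)\qquad\text{and}\qquad Z\ge e^{-\sigma'n}.
\end{equation}
Taking $y=n_0$ and noting that $S(n_0)=\int f_0$, we also get $Z\ge e^{-\delta n}$ for large
$n_0$. Put
$$J:=A_2\log n\qquad\text{and}\qquad n':=n-KJ.$$
By \eqref{E:chi} and \eqref{E:slow},
\begin{equation}\label{E:aux}
\sum_{l>n'}\int\chi_l\le n^{-r}Z .
\end{equation}
In particular, the first inequality in \eqref{E:ind} holds. From now on the factor under
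consideration is $1-\varphi_t$, with $\|t\|=n$. Choose a root $\alpha$ with $\alpha(t)=n$.
Regularity, $u$ and $\cA_j$ will refer to this root.

\begin{lemma}\label{L:crude}
If $\phi:X\to[0,1]$ is $(n',2KJ)$-regular, then
$$\int F_{n'}\phi\ll n^{1/4}Z\Big(\int\phi+e^{-2KJ}\Big).$$
\end{lemma}

\pf For numbers $b_i,b_i'\in[0,1]$ we have
\begin{equation}\label{E:tele}
\Big|\prod_ib_i'-\prod_ib_i\Big|\le\sum_i|b_i'-b_i|\prod_{i'<i}b_{i'}.
\end{equation}
By \eqref{E:lip} and \eqref{E:chi}, for $l\le n$ the Lipschitz constants of the factors with
level in $(l-1,l]$ add up to $O(n^{A+r}e^l)=O(e^{J+l})$. Let $j\le n'$. We apply \eqref{E:tele}
to $F_{j-J}$, which is at least $F_{n'}$, and obtain
$$
\int F_{n'}^{[j]}\ll S(j-J)+\min\{1,e^{-j}\}+\sum_{l\le j-J+1}e^{J+l-j}S(l-1)
\ll e^{\delta(n-j+J)}Z .
$$
Here we used \eqref{E:slow} and $\min\{1,e^{-j}\}\le e^{-\delta j}\le e^{\delta(n-j)}Z$. Thus
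Lemma~\ref{L:key} applies with $y=n'$ and $M\ll e^{\delta(K+1)J}Z$. It remains to note that
$\delta(K+1+2K^2)J\le\frac14\log n$.\eop

Since $r\ge2$, there is a root $\beta$ which is not proportional to $\alpha$ on $\fa$. Let
$$H:=(2DK+12/\kappa+1)J.$$
We divide the indices $t'\prec t$ into four classes.
\begin{itemize}
\item $t'$ is \emph{old} if $\alpha(t')\le n'$.
\item $t'\in\cD^-$ if $\alpha(t')>n'$ and $\beta(t')<\beta(t)-H$.
\item $t'\in\cD^+$ if $\alpha(t')>n'$ and $\beta(t')>\beta(t)+H$.
\item $t'\in\cD$ if $\alpha(t')>n'$ and $|\beta(t')-\beta(t)|\le H$.
\end{itemize}
Note that $\cN_t\subset\cD$. Also, $\cD$ lies in a ball of radius $n$ and in two transversal
slabs of width $O(J)$. Therefore
\begin{equation}\label{E:D}
\#\cD\ll n^{r-2}\log^2n .
\end{equation}
Define
$$
f_{\rm old}:=f_0\prod_{n_0<l\le n'}(1-\chi_l)\prod_{t'\text{ old}}(1-\varphi_{t'}),\qquad
P^\pm:=\prod_{t'\in\cD^\pm}(1-\varphi_{t'}),\qquad f^*:=f_{\rm old}P^-P^+ .
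$$
Every $t'$ with $\|t'\|\le n'$ is old, so $f\le f^*\le f_{\rm old}\le F_{n'}$.

\begin{lemma}\label{L:decouple}
We have $\ \int f^*\psi_t=q_t\int f^*+O(n^{-r}Z)$.
\end{lemma}

We postpone the proof and first complete the induction. By (R1) and (R3),
Lemma~\ref{L:crude} applies to $\varphi_{t'}$ and to $\varphi_t\varphi_{t'}$ for every
$t'\in\cD$. Using \eqref{E:aux} and \eqref{E:D}, we find that
$$
0\le\int f^*-Z\le\sum_{t'\in\cD}\int F_{n'}\varphi_{t'}+n^{-r}Z\ll n^{-3/4}(\log^2n)\,Z .
$$
In the same way, using also \eqref{E:pair},
$$
0\le\int f^*\psi_t-\int f\varphi_t
\le\sum_{t'\in\cD\setminus\cN_t}\int F_{n'}\varphi_t\varphi_{t'}+n^{-r}Z
\ll n^{1/4-r}(\log^2n)\,Z .
$$
As $q_t\le n^{1-r}$, these two estimates and Lemma~\ref{L:decouple} give
$$\int f\varphi_t=\big(q_t+O(n^{1/4-r}\log^2n)\big)Z.$$
For large $n_0$ this implies \eqref{E:ind}. So Proposition~\ref{P:main} is proved modulo
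Lemma~\ref{L:decouple}.\eop

\subsection{Proof of Lemma \ref{L:decouple}}

Let
$$\Phi:=P^-(\psi_t-q_t)P^+\qquad\text{and}\qquad j:=n-KJ/2 .$$
We have to show that $|\int f_{\rm old}\Phi|\ll n^{-r}Z$.

\vspace*{1ex}
\emph{Step 1. Averaging along $u$.} A factor of $f_{\rm old}$ with level $l$ is
$O(n^Ae^{\min\{l,n'\}})$-Lipschitz along $u$. The product of $f_0$ and the factors of
$f_{\rm old}$ that precede it is at most $F_{\min\{l-1,n'\}}$. Hence, for $0\le s\le1$, it follows
from \eqref{E:tele} and \eqref{E:slow} that
$$
\int\big|f_{\rm old}\circ u(se^{-j})-f_{\rm old}\big|
\ll e^{-j}+\sum_{l\le n'+1}e^{J+l-j}S(l-2)\ll e^{-J}Z .
$$
For the last inequality we used $n'-j=-KJ/2$, $K\ge14$, $\delta K\le1$ and $Z\ge e^{-\delta n}$.
Since $m$ is invariant and $|\Phi|\le1$, we conclude that
\begin{equation}\label{E:step1}
\Big|\int f_{\rm old}\Phi\Big|\le\int F_{n'}\,|\cA_j\Phi|+O(e^{-J}Z).
\end{equation}

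\emph{Step 2. The second moment of $\cA_j\Phi$.} Fix $s_1,s_2\in[0,1]$ and write
$u_i:=u(s_ie^{-j})$. Let
$$
\Pi^\pm:=(P^\pm\circ u_1)(P^\pm\circ u_2),\qquad
\Pi^0:=(\psi_t\circ u_1-q_t)(\psi_t\circ u_2-q_t).
$$
If $\|t'\|\le n$, then $a_{t'}u_ia_{-t'}=u(w)$ with $|w|\le e^{KJ/2}$, and so
$\|\Ad u(w)\|\ll e^{DKJ/2}$. By \eqref{E:lip}, the function $\varphi_{t'}\circ u_i$ is therefore
$O(n^Ae^{DKJ/2}e^{\pm\beta(t')})$-Lipschitz along $u^\pm_\beta$. Each of our products has
$O(n^r)$ factors, and the indices $t'$ occurring in $\psi_t$ satisfy
$|\beta(t')-\beta(t)|\le J$. Thus, with $L:=e^{DKJ}$,
\begin{itemize}
\item along $u^+_\beta$, the functions $\Pi^-$ and $\Pi^0$ are Lipschitz with constants
$Le^{\beta(t)-H}$ and $Le^{\beta(t)+J}$ respectively;
\item along $u^-_\beta$, the functions $\Pi^0\Pi^+$ and $\Pi^+$ are Lipschitz with constants
$Le^{-\beta(t)+J}$ and $Le^{-\beta(t)-H}$ respectively.
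\end{itemize}
We apply Lemma~\ref{L:indep} for the root $\beta$, first to the pair $(\Pi^-,\Pi^0\Pi^+)$ and
then to the pair $(\Pi^0,\Pi^+)$. In both cases
$\varepsilon=Le^{(J-H)/2}=e^{-6J/\kappa}$, and so
$$
\int(\Phi\circ u_1)(\Phi\circ u_2)=\int\Pi^-\cdot\int\Pi^0\cdot\int\Pi^++O(e^{-6J}).
$$
Now $0\le\Pi^\pm\le1$ and $\int\Pi^0=\Cov(\psi_t\circ u_1,\psi_t\circ u_2)$. By (R1), (R3) and
the choice of $A_2$, the function $\psi_t$ is $(n,J)$-regular. On integrating over $s_1,s_2$ and
using Lemma~\ref{L:mix}, we obtain
\begin{equation}\label{E:step2}
\int|\cA_j\Phi|\le\|\cA_j\Phi\|_2\ll e^{-3J}.
\end{equation}

\emph{Step 3. Conclusion.} Every index $t'$ occurring in $\Phi$ satisfies $n'<\alpha(t')\le n$.
By (R1) and (R3), $\Phi$ is $(n',(K+1)J)$-regular. By (R2), $|\cA_j\Phi|$ is
$(n',2KJ)$-regular. Lemma~\ref{L:crude} and \eqref{E:step2} now give
$$\int F_{n'}|\cA_j\Phi|\ll n^{1/4}e^{-3J}Z.$$
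Since $e^{-J}\le n^{-r}$, the lemma follows from \eqref{E:step1}.\eop

This completes the proof of Theorem~\ref{T:main}.

\section{The proof of Theorem \ref{T:forms}}

We begin with an observation that is also used in \S\ref{S:balls}. Let $\omega>0$ be continuous
on $\fa\setminus\{0\}$ and homogeneous of degree $1-r$. Comparing the sum in \eqref{E:gamma}
with an integral shows that
\begin{equation}\label{E:omega}
m\big(T^\pm(\bQ_t)\big)\sim\rho_t^r\,\omega(t)\quad(\|t\|\to\infty)
\qquad\Longrightarrow\qquad\gamma^+=\gamma^-=\int_{\|t\|\le1}\omega(t)\,dt .
\end{equation}

Let $G=\mathrm{PSL}_d(\RR)$ and $\Gamma=\mathrm{PSL}_d(\ZZ)$, so that $X=X_d$. Let
$\fa=\{t\in\RR^d:\sum t_i=0\}$ and $\cZ=\fa\cap\ZZ^d$. Then $r=d-1$,
$\|t\|=\max(t_i-t_j)$ and $dt=dt_1\cdots dt_{d-1}$. Take $A=1$ and, for $\tau\neq0$,
$$
\epsilon(\tau)^d:=c\big(\max_i(-\tau_i)\big)^{2-d},\qquad
U_\tau:=\{\Lambda:|v|<\epsilon(\tau)\text{ for some }v\in\Lambda\setminus\{0\}\}.
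$$
Denote the corresponding set $E$ by $E_c$.

\begin{lemma}\label{L:Dani}
We have $\ \{\ell_{d-2}>c\}\subset E_c\subset\{\ell_{d-2}\ge c\}$.
\end{lemma}

\pf Suppose that $\ell_{d-2}(\Lambda)>c$. Then $N(v)\ne0$ for all $v\in\Lambda\setminus\{0\}$.
If $\Lambda\notin E_c$, then there are arbitrarily large $\tau$ and non-zero $v\in\Lambda$ with
$|a_\tau v|<\epsilon(\tau)<1$. It follows that $N(v)<\epsilon(\tau)^d\to0$, so $|v|\to\infty$.
Also $\log|v|\le\max(-\tau_i)$. Hence $N(v)(\log|v|)^{d-2}<c$, which is a contradiction.

Now suppose that $\ell_{d-2}(\Lambda)<c'<c$. Then there are arbitrarily large $v\in\Lambda$ with
$N(v)<\eta^d$, where $\eta^d:=c'(\log|v|)^{2-d}$. Choose $w_i>0$ with $|v_i|\le w_i\le|v|$ and
$\prod w_i=\eta^d$, and put $\tau_i:=\log(\eta/w_i)$. Then $\tau\in\fa$ and
$\max(-\tau_i)\sim\log|v|$. Thus $|a_\tau v|\le\eta<\epsilon(\tau)$ for large $v$, and
$\Lambda\notin E_c$.\eop

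Let $W\subset\RR^d$ be a bounded, open, symmetric star body. By Siegel's formula \cite{Si}, the
mean number of pairs $\pm v$ of primitive lattice vectors in $W$ is $\vol W/(2\zeta(d))$. By
Rogers' formula \cite{Ro}, which applies as $d\ge3$, the mean number of ordered pairs of linearly
independent lattice vectors in $W$ is $(\vol W)^2$. Therefore
\begin{equation}\label{E:Siegel}
m\{\Lambda:\Lambda\cap W\ne\{0\}\}=\frac{\vol W}{2\zeta(d)}+O\big((\vol W)^2\big).
\end{equation}

Let $Q$ be either $Q_t$ or $\bQ_t$, let $\rho$ be its side length, and put
$W_Q:=\bigcup_{\tau\in Q}a_{-\tau}(-1,1)^d$. Each of the sets $T^\pm(Q)$ lies between two sets
of the form appearing in \eqref{E:Siegel}, with $W=(1+o(1))\epsilon(t)W_Q$. To compute
$\vol W_Q$, write $|v_i|=\nu^{1/d}e^{-s_i}$ with $\nu>0$ and $s\in\fa$. In each orthant
$dv=d\nu\,ds$. The condition $v\in W_Q$ says that $\nu<1$ and that $s$ lies in the sum of $Q$ and
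a simplex of diameter $O(\log(1/\nu))$ containing the origin. Hence
$$\vol W_Q=2^d\rho^{d-1}+O(\rho^{d-2}).$$
Taking $Q=Q_t$ shows that \eqref{E:small} holds for small $c$. Taking $Q=\bQ_t$ shows that
\eqref{E:omega} applies with $\omega(t)=2^{d-1}\epsilon(t)^d/\zeta(d)$. By the symmetry
$t\mapsto-t$, we get $\gamma^\pm=\gamma_dc$. So Theorem~\ref{T:main} gives
$\dim E_c=d^2-1-\gamma_dc$ for all $c$ below some $c_d>0$.

By Lemma~\ref{L:Dani}, $E_{c'}\subset\{\ell_{d-2}\ge c\}\subset E_c$ for every $c'>c$. This
proves the dimension formula. Letting $c\to0$ shows that $\{\ell_\lambda>0\}$ has full dimension
for $\lambda\ge d-2$. For $\lambda<d-2$ this set is contained in every $E_c$, so its dimension
is at most $d^2-1-\gamma_dc_d$.\eop

\rem{3} For $d=3$, use the coordinates $x=t_1-t_2$ and $y=t_2-t_3$ on one of the six Weyl
chambers. This gives
$$
\gamma_3=\frac{24}{\zeta(3)}\iint_{x,y\ge0,\ x+y\le1}\frac{dx\,dy}{2x+y}=\frac{24\log2}{\zeta(3)} .
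$$

\section{The proof of Theorem \ref{T:flats}}

Fix any lattice $\cZ\subset\fa$, take $A=1$ and let $c>0$ be small. For large $t\in\cZ$ put
$$z_t:=\inf\{s:\Psi(s)\le c\|t\|^{1-r}\},\qquad U_t:=\{\Delta>z_t\}.$$
Let all other $U_\tau$ be empty, and denote the corresponding set $E$ by $E_c$. By \eqref{E:DL},
$$
z_t\sim\frac{r-1}k\log\|t\|\qquad\text{and}\qquad\Psi(z_t+O(1))\asymp c\|t\|^{1-r}.
$$
Since $\Delta$ is Lipschitz, it follows that \eqref{E:small} holds, that $\gamma^+\ll c$, and that
$$\{L<(r-1)/k\}\ \subset\ E_c\ \subset\ \{L\le(r-1)/k\}.$$
By Theorem~\ref{T:main}, $\dim E_c\to D$ as $c\to0$. It therefore remains to show that
$\gamma^->0$.

Convolve the indicator function of $\{\Delta>z_t+3/2\}$ with a fixed smooth bump function on $G$
of small support. This gives $\theta_t$ with
$$
\mathbf 1_{\{\Delta>z_t+2\}}\le\theta_t\le\mathbf 1_{\{\Delta>z_t+1\}}\le\mathbf 1_{U^-_t}
\qquad\text{and}\qquad\mathcal S(\theta_t)^2\ll\Psi(z_t).
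$$
Let $Y:=\sum_{t'\in\bQ_t\cap\cZ}\theta_{t'}\circ a_{t'}$. Then
$\int Y\asymp c\rho_t^r\|t\|^{1-r}$, which tends to zero. By (F1), $\int Y^2\ll\int Y$. The
Cauchy--Schwarz inequality now gives
$$m\big(T^-(\bQ_t)\big)\ge m\{Y>0\}\gg c\rho_t^r\|t\|^{1-r}.$$
Hence $\gamma^-\gg c$, and $\dim E_c<D$.\eop

\section{The proof of Theorem \ref{T:balls}}\label{S:balls}

Take $U_t=B_t$ for large $t\in\cZ$, let all other $U_\tau$ be empty, and take $A=1$. The radius
$\varrho$ of $B_t$ is of order $\|t\|^{(1-r)/D}$, and $r-1<D$. Hence
$m(U^\pm_{t'})\sim c\|t\|^{1-r}$ uniformly for $t'\in\bQ_t\cap\cZ$, and \eqref{E:small} holds for
small $c$. All of these sets $U^\pm_{t'}$ lie in $B:=B(p,2\varrho)$.

We claim that for $v\in\cZ\setminus\{0\}$,
\begin{equation}\label{E:return}
m(B\cap a_{-v}B)\ll\big(e^{-\|v\|}+\varrho\big)\,m(B).
\end{equation}
Choose a root $\alpha$ with $\alpha(v)=\|v\|$ and let $u=u^+_\alpha$. For small $\varrho$, an
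orbit of $u$ spends time $O(\varrho)$ in $B$ during any time interval of length one. So, by
\eqref{E:conj}, for every $x$ the proportion of $s\in[0,\varrho]$ with $a_vu(s)x\in B$ is
$O(e^{-\|v\|}+\varrho)$. Also, $u(s)x\in B$ implies that $x\in B(p,3\varrho)$. Averaging
$m\{x:u(s)x\in B\cap a_{-v}B\}$ over $s\in[0,\varrho]$ proves \eqref{E:return}.

For each fixed $v\neq0$ we have $a_vp\ne p$, so $B\cap a_{-v}B$ is empty once $\varrho$ is small.
Since $\rho_t^r\varrho\to0$, it follows from \eqref{E:return} that
$$\sum_{v\in\cZ,\ 0<\|v\|\ll\rho_t}m(B\cap a_{-v}B)=o\big(m(B)\big).$$
By inclusion--exclusion, \eqref{E:omega} applies with $\omega(t)=c\|t\|^{1-r}$. Finally,
$$\int_{\|t\|\le1}\|t\|^{1-r}dt=r\vol\{t\in\fa:\|t\|\le1\},$$
and the result follows from Theorem~\ref{T:main}.\eop

\end{document}
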